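# Asymptotic Equivalence of Diffusions and Their Euler Schemes with Unknown Diffusion Matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare, in Le Cam's sense, a discretely observed diffusion with its Gaussian discretisation when the coefficients range over non-parametric classes. For a state-dependent diffusion coefficient, asymptotic equivalence was known for scalar models with that coefficient given, provided the number of observations $n$ and the step-size $\Delta$ satisfy $n\Delta^2\to0$. We prove equivalence in every dimension, with both drift and diffusion matrix unknown, for elliptic diffusions and for hypo-elliptic chains of integrators. On a fixed time interval it holds for diffusion matrices of any Hölder smoothness $s>1$, and in the elliptic case it fails for Lipschitz ones. For sufficiently smooth periodic elliptic models it holds under the weak design condition $n\Delta^p\to0$, with $p$ arbitrary.

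## 1 Introduction

We ask whether a discretely observed Stochastic Differential Equation (SDE) carries the same statistical information as its Gaussian discretisation. Let $W$ be a $d$-dimensional Brownian motion, $r\ge1$ and $N=rd$. For $x=(x^1,\dots,x^r)\in(\mathbb R^d)^r$ and $v\in\mathbb R^d$, put $Ax=(x^2,\dots,x^r,0)$ and $Bv=(0,\dots,0,v)$. The model is
$$dX_t=AX_t\,dt+B\{b(X_t)\,dt+a^{1/2}(X_t)\,dW_t\},\qquad X_0=x_0,\tag{SDE}$$
and the parameter is the pair of functions $\theta=(b,a)$. The case $r=1$ is a general elliptic diffusion. For $r\ge2$ the model is hypo-elliptic, with one rough block and $r-1$ smooth ones.

Freezing the coefficients between the times $t_i=i\Delta$ gives the locally Gaussian scheme
$$dZ_t=AZ_t\,dt+B\{b(Z_{t_i})\,dt+a^{1/2}(Z_{t_i})\,dW_t\},\quad t\in[t_i,t_{i+1}],\qquad Z_0=x_0.\tag{LG}$$
For $r=1$ this is the Euler scheme. For $r=2,3$ it is the scheme behind the contrasts of Gloter and Yoshida (2021) and Iguchi et al. (2023).

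Let $\mathcal E^1_n$, $\mathcal E^0_n$ and $\mathcal E^{\mathrm c}_n$ be the experiments of observing $(X_{t_i})_{i\le n}$, $(Z_{t_i})_{i\le n}$ and $(X_t)_{t\le n\Delta}$, where $\Delta=\Delta_n\to0$. The deficiency of $(P_\theta)$ with respect to $(Q_\theta)$ is $\inf_K\sup_\theta\mathrm{TV}(KP_\theta,Q_\theta)$, the infimum running over Markov kernels that do not depend on $\theta$. Le Cam's distance $\mathfrak D$ is the larger of the two deficiencies, and asymptotic equivalence means $\mathfrak D\to0$ (Le Cam, 1986).

Gaussian substitutes for the likelihood are well understood in parametric models. Kessler (1997) obtained efficient estimators for scalar diffusions under $n\Delta^p\to0$. Iguchi and Beskos (2023) obtained asymptotically normal estimators for hypo-elliptic models under the same condition.

Non-parametric equivalence with the Euler scheme was proved for constant diffusion coefficients by Milstein and Nussbaum (1998) and Dalalyan and Reiß (2006, 2007). The closest work to ours is Genon-Catalot and Larédo (2014), who treated a scalar diffusion with a known, non-constant coefficient under $n\Delta^2\to0$. Mariucci (2016) gave a small-noise version. Unknown variances have been handled in models with independent noise (Carter, 2007; Reiß, 2011). On the other hand, Wang (2002) showed that a GARCH model is not equivalent to its diffusion limit.

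Two questions remained after Genon-Catalot and Larédo (2014), and we know of no later solution to either. Does equivalence hold for a general diffusion *matrix*? Does it hold when the diffusion coefficient is *unknown*? Our contributions are as follows.

**(a)** For known $a$, we prove equivalence for all $d$ and $r$. Under the smoothness used in the scalar theory, the condition is again $n\Delta^2\to0$.

**(b)** For unknown $a$, we prove equivalence for all $d$ and $r$, without any recurrence assumption. The equivalence map is explicit and causal.

**(c)** For smooth periodic elliptic models with both coefficients unknown, we reach $n\Delta^p\to0$ for any $p$.

**(d)** For $r=1$, we show that the design condition in (a) is sharp. So is the smoothness required in (b) on a fixed time interval.

| Work | Model | Diffusion matrix | Design condition |
|---|---|---|---|
| Genon-Catalot and Larédo (2014) | $d=r=1$ | known, $C^2$ | $n\Delta^2\to0$ |
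| Theorem 3.1 | all $d,r$ | known, $C^s$, $1<s\le2$ | $n\Delta^s\to0$ |
| Theorem 3.2 | all $d,r$ | unknown, $C^s$, $s>1$ | $n\Delta^p\to0$, $p<\frac{2s}{s+1}$ |
| Theorem 3.3 | all $d$, $r=1$, periodic | unknown, $s\ge s_0(p,d)$ | $n\Delta^p\to0$, any $p$ |

*Table 1: Equivalence results for state-dependent diffusion coefficients.*

We build on the central device of Iguchi and Beskos (2023). They centre each block of an increment to its own order and divide it by its own power of $\Delta$, which makes the leading covariance positive definite. They then expand to arbitrary order while inverting only that matrix. They apply this to two moments, and we apply it to the whole transition law.

Section 2 gives the assumptions and the equivalence map, Section 3 the theorems and Section 4 two applications. The proofs are in Section 5, with technical lemmas deferred to the appendices. Section 6 lists what remains open.

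**Notation.** We put $\varepsilon=\sqrt\Delta$, $\bar s=\min(s,2)$ and $\langle y\rangle=1+|y|$. The operators $\partial$ and $\mathrm{Div}$ act on all $N$ coordinates, while $\nabla$ and $\mathrm{div}$ act on the rough block only. We write $H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. For a polynomial $w$, $|w|$ is the norm of its coefficient vector. Constants $c,C$ and those in $O(\cdot)$ depend only on $d,r,s,L$ and on the exponents under discussion. The step $\Delta$ is always taken small enough.

## 2 Model Assumptions and Equivalence Maps

### 2.1 Conditions on the Coefficients

For a function $f$ on $\mathbb R^N$, put $f_x(t,y)=f(e^{tA}x+y)$ and
$$\|f\|_s=\sup_x\|f_x\|_{C^s([0,1]\times\{|y|\le1\})}.$$
With $k=\lceil s\rceil-1$, the $C^s$ norm is the largest of the suprema of the derivatives of order at most $k$ and the $(s-k)$-Hölder constants of those of order $k$, taken entrywise. Fix $L\ge2$ and $s>1$. Let $\Theta_s$ be the set of $\theta$ satisfying:

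**H1.** $L^{-1}I\le a(x)\le LI$ for all $x$.

**H2.** $\|a\|_s\le L$ and $\|b\|_{s-1}\le L$.

**Remark 2.1.** For $r=1$, $\|\cdot\|_s$ is equivalent to the usual Hölder norm. For $r\ge2$ it also measures regularity along the flow $e^{tA}$. It is finite for $C^s$ functions that depend only on $x^r$ or are constant outside a ball. Section 4.2 removes this restriction on bounded time intervals. By Girsanov's theorem, (SDE) has a unique weak solution.

### 2.2 Construction of the Equivalence Map

#### 2.2.1 Review of the Scalar Construction

If $a$ is constant, Girsanov's theorem compares (SDE) and (LG) directly, and the identity serves as the kernel. Genon-Catalot and Larédo (2014) reduce the scalar problem to this case by a random time change. The time change requires knowledge of $a$, and a single clock cannot normalise a general matrix. We modify the increments instead.

#### 2.2.2 Standardisation and Expansion

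Let $D_u=\mathrm{Diag}(u^{2r-1}I_d,\dots,u^3I_d,uI_d)$, so that $D_u^{-1}AD_u=u^{-2}A$ and $D_uB=uB$. Given $X_0=x$, the process $Y_t=D_\varepsilon^{-1}(X_{\Delta t}-e^{\Delta tA}x)$ satisfies, for a new Brownian motion,
$$dY_t=AY_t\,dt+B\{\mathsf b(t,Y_t)\,dt+\mathsf a^{1/2}(t,Y_t)\,dW_t\},\qquad Y_0=0,\tag{2.1}$$
where $\mathsf a(t,y)=a_x(\Delta t,D_\varepsilon y)$ and $\mathsf b(t,y)=\varepsilon b_x(\Delta t,D_\varepsilon y)$. Let $P^1_\theta(x)$ be the law of $Y_1$. Its counterpart for (LG) is
$$P^0_\theta(x)=\mathcal N\big(\varepsilon\mu b(x),\Sigma\otimes a(x)\big),\qquad \mu=\int_0^1e^{tA}B\,dt,\qquad\Sigma_{jl}=\int_0^1\frac{t^{r-j}}{(r-j)!}\frac{t^{r-l}}{(r-l)!}\,dt.$$
The Gram matrix $\Sigma$ is positive definite. By (2.1), both laws have uniformly sub-Gaussian tails, mean $O(\varepsilon)$ and second moment $\Sigma\otimes a(x)+O(\varepsilon)$.

Let $\phi$ be the density of $\mathcal N(0,\Sigma\otimes a(x))$. For finite signed measures, write $\nu\sim_\delta\nu'$ if
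$$\Big|\int f\,d(\nu-\nu')\Big|\le\delta\|f\|_{L^2(\phi)}+\delta^2\|f\|_\infty\quad\text{for all bounded measurable }f.$$

**Proposition 2.1.** *Let $\theta\in\Theta_s$ and $k=\lceil s\rceil-1$. Then*
$$P^1_\theta(x)\sim_{C\varepsilon^s}\Big(1+\sum_{j=1}^k\varepsilon^jc_j\Big)\phi,$$
*where the $c_j$ are polynomials in $y$ of bounded degree. Their coefficients are universal polynomials in $a(x)^{-1}$ and in the derivatives at the origin of $a_x$ (of orders $0,\dots,k$) and of $b_x$ (of orders $0,\dots,k-1$). Moreover,*
$$c_1\phi=-\mathrm{Div}\big[\{\mu b(x)+q(a(x),\partial a(x);\cdot)\}\phi\big].$$
*Here $q(a,g;\cdot)$ is a quadratic vector field, centred under $\mathcal N(0,\Sigma\otimes a)$, whose coefficients are polynomials in $a$, $a^{-1}$ and $gB$.*

The proof is in Appendix A.2.

#### 2.2.3 The Map

Let $\xi_0,\dots,\xi_n$ be the data of $\mathcal E^\iota_n$, $\iota\in\{0,1\}$. We construct a sequence $\xi'$ that imitates the data of $\mathcal E^{1-\iota}_n$.

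Fix a matrix $G$ for which all eigenvalues of $A-BG$ equal $-1$. This is possible because $A-BG$ has companion form. Choose integers $m$ and $i_0$, and put $\tau=m\Delta$. Let $\hat a_i,\hat g_i$ be estimates of $a(\xi_i),\partial a(\xi_i)$ based on $\xi_0,\dots,\xi_i$. We require that $\hat a_i$ satisfies H1, and that $\hat g_i$ is a linear map into the symmetric matrices with entries in $[-L,L]$.

Starting from $\xi'_0=x_0$, set
$$Y_i=D_\varepsilon^{-1}(\xi_{i+1}-e^{\Delta A}\xi_i),\qquad U_i=\xi'_i-\xi_i,\qquad V_i=D_{\sqrt\tau}^{-1}U_i,$$
$$\xi'_{i+1}=e^{\Delta A}\xi'_i+D_\varepsilon\{Y_i+w_i(Y_i)\}.\tag{2.2}$$
Here $w_i=0$ for $i<i_0$, and otherwise
$$w_i(y)=(1-2\iota)\,\varepsilon\,q(\hat a_i,\hat g_i;y)+\tfrac12\big(I_r\otimes\hat g_i[U_i]\hat a_i^{-1}\big)y-m^{-1/2}BGV_i.\tag{2.3}$$

**Remark 2.2.** The first term of (2.3) removes or inserts the skewness of the diffusion. Doing so displaces the path, and the second term adjusts the covariance to the new position. The third term keeps the displacement small. Polynomial perturbations of Gaussian variables are used for pathwise approximation by Davie (2015). The feedback follows the idea of asymptotic coupling (Hairer et al., 2011).

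**Example 1.** For $d=r=1$, $q(a,g;y)=\frac g4(y^2/a-1)$ is the Milstein term. The map from the diffusion to the Euler scheme replaces $Y_i$ by
$$Y_i-\frac{\varepsilon\hat g_i}{4}\Big(\frac{Y_i^2}{\hat a_i}-1\Big)+\frac{\hat g_iU_i}{2\hat a_i}Y_i-\frac{\varepsilon}{\tau}U_i.$$

## 3 Asymptotic Equivalence of the Experiments

We begin with a known diffusion matrix.

**Theorem 3.1 (Known diffusion matrix).** *Let $s>1$, and index the experiments by the elements of $\Theta_s$ with a given $a$. Then*
$$\mathfrak D(\mathcal E^1_n,\mathcal E^0_n)+\mathfrak D(\mathcal E^1_n,\mathcal E^{\mathrm c}_n)\le C\sqrt{n\Delta^{\bar s}}.$$

Next, both coefficients are unknown.

**Theorem 3.2 (Unknown diffusion matrix).** *Let $s>1$, and index the experiments by $\Theta_s$. For every $p<2s/(s+1)$,*
$$\mathfrak D(\mathcal E^1_n,\mathcal E^0_n)^2\le C\big(\Delta^{1/(s+1)}+n\Delta^p\big).$$
*In particular, the experiments are asymptotically equivalent whenever $n\Delta$ is bounded.*

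To go beyond $n\Delta^2\to0$ we add one condition.

**H3.** $r=1$, and $a$ and $b$ are $\mathbb Z^d$-periodic.

**Theorem 3.3 (Weak design).** *Let $p\ge2$ be an integer and $s\ge s_0=1+4p+100p(4p+d)$. Index the experiments by the elements of $\Theta_s$ satisfying H3. If $n\Delta^p\to0$, then $\mathfrak D(\mathcal E^1_n,\mathcal E^0_n)\to0$.*

Some relation between smoothness and design is unavoidable.

**Theorem 3.4 (Non-equivalence).** *Let $r=1$, $s\ge1$ and $\liminf n\Delta^s>0$. Then $\liminf\mathfrak D(\mathcal E^1_n,\mathcal E^0_n)>0$ over each of the following sets of periodic coefficients:*

*I. $b=0$, and $a$ satisfies H1 and $\|a\|_s\le L$.*

*II. For $s>1$: $a=I$ and $\|b\|_{s-1}\le L$.*

**Remark 3.1.** By part II, the condition $n\Delta^s\to0$ in Theorem 3.1 cannot be weakened for $1<s\le2$. By part I with $s=1$, the assumption $s>1$ in Theorem 3.2 is sharp on a fixed time interval, even when the drift is known. Theorem 3.3 is false for $s<p$. We have not optimised $s_0$.

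## 4 Applications

### 4.1 Transfer of Statistical Procedures

For losses with values in $[0,1]$, any risk function attainable in one experiment is attainable in the other up to $\mathfrak D$. Minimax lower bounds proved from the explicit likelihood of (LG) therefore hold for (SDE). Under Theorems 3.1 and 3.2, a test or confidence band designed for (LG) keeps its asymptotic error probabilities when it is applied to diffusion data transformed by (2.2).

### 4.2 Langevin Equations on a Bounded Time Interval

Let $n\Delta$ be bounded and $s>1$. Consider a family with $|b(x)|^2+|a(x)|\le L(1+|x|^2)$. Assume that on each ball the family is uniformly elliptic, with $a$ and $b$ bounded in the ordinary $C^s$ and $C^{s-1}$ norms. For $r=2$ this covers underdamped Langevin equations with noise depending on position and velocity. Then $\mathfrak D(\mathcal E^1_n,\mathcal E^0_n)\to0$.

Indeed, take a smooth cut-off $0\le\chi\le1$ equal to one on $\{|x|\le R\}$, and replace $\theta$ by $(\chi b,\chi a+(1-\chi)I)$. Each law changes by at most the probability of leaving that ball, which is $O(R^{-2})$ uniformly. The new coefficients lie in $\Theta_s$ for some $L=L(R)$. Apply Theorem 3.2 and then let $R\to\infty$.

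## 5 Proof of Main Results

### 5.1 Proof of Theorems 3.1 and 3.2

We bound the error of one transition, then the displacement $U_i$, and finally choose the estimates. Put
$$e_i=|\hat a_i-a(\xi_i)|+|(\hat g_i-\partial a(\xi_i))D_{\sqrt\tau}|.$$
Let $H_i$ be the Hellinger distance between $P^{1-\iota}_\theta(\xi'_i)$ and the law of $Y_i+w_i(Y_i)$ given $\xi_0,\dots,\xi_i$. Lemmas 5.1–5.3 hold for both values of $\iota$ and are proved in Appendix B.

**Step 1.**

**Lemma 5.1.** *For $i<i_0$, $H_i\le C\varepsilon$. For $i\ge i_0$ and $\tau\le1$,*
$$H_i\le C\big\{\varepsilon^{\bar s}+|U_i|^{\bar s}+m^{-1/2}(e_i+|V_i|)+e_i|V_i|\big\}.$$

**Step 2.**

**Lemma 5.2.** *There are constants $m_0$ and $\tau_0\in(0,1]$ with the following property. Suppose that $m\ge m_0$, $\tau\le\tau_0$ and*
$$\sup_{i\ge i_0}\|e_i\|_{L^4}\le\eta,\qquad m^{-1/2}\le\eta\le(m\tau)^{-1/2}.\tag{5.1}$$
*Then $\|V_i\|_{L^4}\le C\eta\sqrt\tau\le Cm^{-1/2}$ and $\|U_i\|_{L^4}\le C\varepsilon$ for all $i$.*

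Under these conditions, the two lemmas and the Cauchy–Schwarz inequality give $\mathbb EH_i^2\le C(\Delta^{\bar s}+\eta^2/m)$ for $i\ge i_0$. If the estimates do not use the unknown parameter, Lemma A.1 yields
$$\mathfrak D(\mathcal E^1_n,\mathcal E^0_n)^2\le C\big(i_0\Delta+n\Delta^{\bar s}+n\eta^2/m\big).\tag{5.2}$$

**Step 3.** Suppose first that $a$ is unknown.

**Lemma 5.3.** *Let $i_0=m=\lceil\Delta^{-s/(s+1)}\rceil$. There are estimates, not depending on $\theta$, such that $\sup_{i\ge m}\|e_i\|_{L^4}\le C\Delta^{-\alpha}m^{-1/2}$ for each $0<\alpha<1/(2s+2)$.*

Here $\tau\asymp\Delta^{1/(s+1)}$, so (5.1) holds with $\eta=C\Delta^{-\alpha}m^{-1/2}$. The last term of (5.2) is $O(n\Delta^{2s/(s+1)-2\alpha})$. Since $2s/(s+1)<\bar s$, taking $\alpha$ small proves Theorem 3.2.

If $a$ is known, use the true values as estimates, with $i_0=0$, $m=\lfloor\tau_0/\Delta\rfloor$ and $\eta=m^{-1/2}$. Then (5.2) bounds the first distance in Theorem 3.1.

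For the second distance, we need only construct a continuous path from the discrete data. Join consecutive observations by bridges of the model with $b=0$. On one step from $x$, let $\ell$ be the Girsanov density with respect to that model. The reconstructed piece has density $\bar\ell=\mathbb E[\ell\mid X_\Delta]$, with expectations taken under $b=0$. By Itô's isometry,
$$\sqrt\ell=1+\tfrac12b(x)^\top a(x)^{-1}(X^r_\Delta-x^r)+O_{L^2}(\varepsilon^{\bar s}).$$
Since $\sqrt{\bar\ell}\ge\mathbb E[\sqrt\ell\mid X_\Delta]$, we get
$$\mathbb E\big(\sqrt\ell-\sqrt{\bar\ell}\big)^2\le2\,\mathbb E\,\mathrm{Var}(\sqrt\ell\mid X_\Delta)\le C\Delta^{\bar s}.$$
Lemma A.1, applied to the pieces of path, completes the proof. ∎

### 5.2 Proof of Theorem 3.3 (Weak Design)

The feedback in (2.3) is itself too costly when $n\Delta^2$ is large. We use (2.2) only on an initial segment, and afterwards couple likelihood ratios on blocks, as in Nussbaum (1996) and Grama and Nussbaum (1998). Put $J=4p$ and
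$$\rho(\theta,\theta_0)=\|a-a_0\|_{J,\infty}+\varepsilon\|b-b_0\|_{J,\infty},$$
where $\|\cdot\|_{J,\infty}$ is the supremum of the derivatives of order at most $J$. The next two lemmas hold for both values of $\iota$ and are proved in Appendix C.

**Lemma 5.4.** *Let $\Delta^{-5/4}\le m\le\Delta^{-p}$ and $m'\le m$. For each $\theta_0$ in the model and $x,z\in\mathbb R^d$, there is a kernel, measurable in $(x,z)$, with the following property. Whenever $\rho(\theta,\theta_0)\le m^{-1/2}$, it maps the law under $\theta$ of $m'$ steps of chain $\iota$ from $x$ to within total variation $C\Delta^{1/16}$ of the law under $\theta$ of $m'$ steps of chain $1-\iota$ from $z$.*

**Lemma 5.5.** *For $\Delta^{-3/2}\le i\le\Delta^{-p}$ there is an estimator $\hat\theta_i(\xi_0,\dots,\xi_i)$, taking finitely many values in the model, such that*
$$\mathbb P_\theta\big(\rho(\theta,\hat\theta_i)>\Delta^{-1/50}i^{-1/2}\big)\le C\Delta^{1/50}.$$

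Transform the first $i_1=\lceil\Delta^{-3/2}\rceil$ steps, or all of them if $n\le i_1$, by Theorem 3.2 with exponent $8/5$. The error is $o(1)$.

Divide the remaining steps into epochs $(i,2i]$ with $i=i_1,2i_1,4i_1,\dots$. There are $O(\log(1/\Delta))$ epochs. Cut the epoch starting at $i$ into $O(\Delta^{-1/25})$ blocks of length at most $m=\lfloor i\Delta^{1/25}\rfloor$. On each block apply Lemma 5.4, with $\theta_0=\hat\theta_i$ and with $x,z$ the current input and output states. Outside the event in Lemma 5.5 we have $\rho(\theta,\hat\theta_i)\le m^{-1/2}$.

Couple the output maximally with the target chain, one block at a time. The probability that they ever differ is at most
$$o(1)+C\log(1/\Delta)\big(\Delta^{1/50}+\Delta^{1/16-1/25}\big),$$
which tends to zero uniformly in $\theta$. ∎

### 5.3 Proof of Theorem 3.4 (Non-Equivalence)

We perturb only the first coordinate, so we may take $d=1$. Fix small $\omega,\gamma>0$. Choose $\lambda\in2\pi\mathbb N$ with $\omega_n=\lambda\varepsilon\to\omega$, and put $\eta=\gamma/\sqrt n$. We test $(b,a)=(0,1)$ against
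$$(\eta\varepsilon^{-1}\cos\lambda x,\ 1)\quad(l=1)\qquad\text{or}\qquad(0,\ 1+\eta\cos\lambda x)\quad(l=2).$$
The relevant Hölder norm of the perturbation is $O(\gamma(n\Delta^s)^{-1/2})$. For small $\gamma$, the alternatives therefore lie in sets II and I respectively.

Put $\varphi=\lambda x$. In (2.1) we have $\mathsf b=\eta\cos(\varphi+\omega_ny)$ or $\mathsf a=1+\eta\cos(\varphi+\omega_ny)$. This is a smooth, uniformly elliptic family over a compact set of $(\eta,\varphi,\omega_n)$. Its density at time one is positive and jointly smooth. Its score is the conditional expectation of a Skorokhod integral that is bounded in $L^4$ (Gobet, 2001). By Vitali's theorem, the $\eta$-derivative of the root density is continuous in $L^2(dy)$. Hence the family is differentiable in quadratic mean at $\eta=0$, uniformly in $(\varphi,\omega_n)$.

Let $\phi_t$ be the $\mathcal N(0,t)$ density. At frequency $\omega$, Duhamel's formula gives the derivative of the density as
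$$l^{-1}(-\partial_y)^l\int_0^1\phi_{1-t}*\big(\cos(\varphi+\omega\,\cdot)\phi_t\big)\,dt.$$
In terms of Hermite polynomials,
$$\phi_{1-t}*(e^{\mathrm i\omega\cdot}\phi_t)=\phi_1\,e^{-\omega^2t/2}\sum_{j\ge0}\frac{(\mathrm i\omega t)^j}{j!}\mathrm{He}_j.$$
The score is therefore $\mathrm{Re}(e^{\mathrm i\varphi}\Psi^1)$, where
$$\Psi^1=\frac1l\sum_{j\ge0}\frac{(\mathrm i\omega)^j\kappa_j}{j!}\mathrm{He}_{j+l},\qquad\kappa_j=\int_0^1t^je^{-\omega^2t/2}\,dt.$$
For the Euler scheme the same holds with $\Psi^0=\mathrm{He}_l/l$.

Under the null hypothesis, the phases $\varphi_i=\lambda\xi_i$ form a Gaussian random walk with step variance $\omega_n^2$. Thus $n^{-1}\sum_ie^{2\mathrm i\varphi_i}\to0$ in $L^2$, and the averaged conditional variance of the score tends to $I^\iota=\frac12\int|\Psi^\iota|^2\phi_1$. The scores are centred and have bounded fourth moments, so the martingale central limit theorem applies.

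These facts are the hypotheses of Jeganathan's $L^2$-regularity criterion, in the triangular form of Fukasawa and Ogihara (2020, Theorem 2.1). It shows that the log-likelihood ratio converges in law to $\mathcal N(-\gamma^2I^\iota/2,\gamma^2I^\iota)$. The total variation distance between the two hypotheses thus converges to a strictly increasing function of $I^\iota$. Finally,
$$\frac{I^1}{I^0}=\sum_{j\ge0}\frac{(j+l)!}{l!\,(j!)^2}\,\omega^{2j}\kappa_j^2=\begin{cases}1-\omega^4/48+O(\omega^6),&l=1,\\ 1+\omega^2/4+O(\omega^4),&l=2.\end{cases}$$
For small $\omega$ the two limiting distances differ. For each $n$ the two distances differ by at most $2\mathfrak D$, which proves the theorem. ∎

## 6 Conclusions

A diffusion and its locally Gaussian scheme are asymptotically equivalent in every dimension, and the diffusion matrix need not be known. For elliptic models we found the exact smoothness threshold on a fixed time interval, and the exact design condition for known $a$ with $1<s\le2$. Three questions are not settled here.

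1. *The exact design boundary for unknown $a$ on growing intervals.* There is a gap between the sufficient conditions of Theorems 3.2–3.3 and the necessary condition $n\Delta^s\to0$.
2. *Weak designs and lower bounds for $r\ge2$.* Proposition 2.1 holds to every order for all $r$, but Appendix C uses compactness of the torus.
3. *Unknown drifts in the smooth blocks.* The standardisation would then depend on the parameter.

## Appendix A: Preliminaries

### A.1 Two Auxiliary Results

The first lemma is a version of a classical bound for the Hellinger process (Jacod and Shiryaev, 2003, Chapter V).

**Lemma A.1.** *Let $(\xi'_i)_{i\le n}$ be an adapted sequence in a Polish space with $\xi'_0$ fixed. Let $R_i$ be the law of $\xi'_{i+1}$ given the past, and let $Q$ be a Markov kernel. Put $\Xi=\sum_i\mathbb EH^2(R_i,Q(\xi'_i))$. Then the law of $\xi'$ is within total variation $9\sqrt\Xi$ of that of the $Q$-chain.*

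*Proof.* Assume $\Xi\le1$. By convexity of $H^2$ we may use the natural filtration of $\xi'$. Let $(1+u_i)^2$, with $u_i\ge-1$, be the density at $\xi'_{i+1}$ of the absolutely continuous part of $Q(\xi'_i)$ with respect to $R_i$. With $\ell=\prod_i(1+u_i)^2$, the distance is at most $\mathbb E(1-\ell)_+$.

Given the past, $u_i$ has mean $-\frac12H^2(R_i,Q(\xi'_i))$ and second moment at most $H^2(R_i,Q(\xi'_i))$. So the event $\{\min_iu_i<-\frac12\}$ has probability at most $4\Xi$. Off this event, $\log(1+u_i)\ge u_i-u_i^2$, whence $(1-\ell)_+\le2|\sum u_i|+2\sum u_i^2$. Since $\mathbb E|\sum u_i|\le\sqrt\Xi+\Xi/2$, the claim follows. ∎

**Lemma A.2.** *Let $P,P'$ be probability measures with $P\sim_\delta(1+c)\phi$ and $P'\sim_\delta(1+c)\phi$, where $\int c^4\phi\le\delta^2$. Then $H(P,P')\le5\delta$.*

*Proof.* Put $f=d(P-P')/d(P+P')$ and $F=\|f\|_{L^2(\phi)}$. Then $|f|\le1$ and
$$H^2(P,P')\le\int f^2\,d(P+P')=\int f\,d(P-P')\le2\delta F+2\delta^2.$$
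Apply the hypothesis to $f^2$ and use $|c|\le\frac12+8c^4$. This gives
$$F^2\le\int f^2dP+\tfrac12F^2+8\delta^2+\delta F+\delta^2.$$
Hence $\frac12F^2\le3\delta F+11\delta^2$, so $F\le9\delta$ and $H^2\le20\delta^2$. ∎

### A.2 Proof of Proposition 2.1

Closed-form density expansions appear in Aït-Sahalia (2008) and, for degenerate models, in Iguchi et al. (2022). We need a weighted $L^2$ remainder under Hölder assumptions. We obtain it from an energy estimate, related to the entropy method of Bogachev et al. (2016).

*Taylor expansion.* Give $t$ weight $2$ and the entries of $y^j$ weight $2(r-j)+1$. Let $\mathsf a_j$ be the part of weight $j$ of the Taylor polynomial of $a_x$, and $\mathsf b_j$ the part of weight $j-1$ of that of $b_x$. For $u,t\in[0,1]$,
$$\begin{aligned}a_x(u^2t,D_uy)&=a(x)+\textstyle\sum_{j=1}^ku^j\mathsf a_j(t,y)+O(u^s\langle y\rangle^s),\\ u\,b_x(u^2t,D_uy)&=\textstyle\sum_{j=1}^ku^j\mathsf b_j(t,y)+O(u^s\langle y\rangle^s),\end{aligned}\tag{A.1}$$
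and the first line may be differentiated once in $y$. This is Taylor's theorem when $|D_uy|\le1$. Otherwise it follows from the boundedness of $a$, $\partial a$ and $b$.

Write $\zeta=D_{\sqrt t}^{-1}y$, and apply (A.1) at the point $(1,\zeta)$ with $u=\varepsilon\sqrt t$. The remainder $\mathsf a-a(x)-\sum\varepsilon^j\mathsf a_j$ is $O(\varepsilon^st^{s/2}\langle\zeta\rangle^s)$. Its $\nabla$-derivative and $\mathsf b-\sum\varepsilon^j\mathsf b_j$ are $O(\varepsilon^st^{(s-1)/2}\langle\zeta\rangle^s)$.

Mollifying $a_x$ and $b_x$ in $y$ preserves these bounds up to constants. The Taylor coefficients converge, and so do the laws, by weak uniqueness. We may therefore assume that the coefficients have bounded $y$-derivatives of every order. By approximation, it also suffices to treat $f\in C_c^\infty$.

*Construction of the $c_j$.* Let $Y^\circ$ solve (2.1) with $\mathsf b=0$ and $\mathsf a=a(x)$. Denote its generator by $\mathcal L_0$ and its density at time $t$ by $\phi_t$. Under $\phi_t$, the variable $\zeta$ has density $\phi$. Define
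$$\mathcal Jh=\mathsf bh-\tfrac12\mathrm{div}\big((\mathsf a-a(x))h\big),\qquad\mathcal J_jh=\mathsf b_jh-\tfrac12\mathrm{div}(\mathsf a_jh).$$
The generator $\mathcal L$ of (2.1) then satisfies $\int h(\mathcal L-\mathcal L_0)v=\int\nabla v\cdot\mathcal Jh$.

Starting from $\nu^0=\phi_t$, we solve
$$(\partial_t-\mathcal L_0^*)\nu^j=-\mathrm{div}\sum_{l=1}^j\mathcal J_l\nu^{j-l},\qquad\nu^j=t^{j/2}c_j(\zeta)\phi_t.\tag{A.2}$$
By induction and homogeneity, the right side of the equation is $t^{j/2-1}\pi_j(\zeta)\phi_t$ for a polynomial $\pi_j$. Duhamel's formula and the self-similarity of $Y^\circ$ give the solution
$$c_j(y)=\int_0^1t^{j/2-1}\,\mathbb E\big[\pi_j(D_{\sqrt t}^{-1}Y^\circ_t)\mid Y^\circ_1=y\big]\,dt.$$
The conditional law is $\mathcal N((M_t\otimes I)y,\ C_t\otimes a(x))$, with $M_t$ and $C_t$ bounded and independent of $\theta$. So $c_j$ is a polynomial of the stated form.

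The term $\mathsf b_1=b(x)$ contributes $-\mathrm{Div}(\mu b(x)\phi)$ to $c_1\phi$. The term $\mathsf a_1=\partial a(x)[By^r]$ contributes $\kappa\phi$, with $\kappa$ odd and of degree at most three. Its source $\frac12\mathrm{div}\,\mathrm{div}(\mathsf a_1\phi_t)$ annihilates affine functions, and the semigroup of $Y^\circ$ maps affine functions to affine functions. Hence $\kappa$ lies in the third Hermite space of $\phi$. The field $q=\frac13(\Sigma\otimes a(x))\partial\kappa$ is then quadratic and centred, and $-\mathrm{Div}(q\phi)=\kappa\phi$.

*Energy estimate.* Let $v(t,y)=\mathbb E[f(Y_1)\mid Y_t=y]$. It has bounded spatial derivatives and solves $(\partial_t+\mathcal L)v=0$. Put $\beta=\mathcal J\phi_t/\phi_t$. Since $|\mathsf a-a(x)|\le C\varepsilon\sqrt t\langle\zeta\rangle$ and $|\nabla\log\phi_t|\le C|\zeta|/\sqrt t$, we have $|\beta|\le C\varepsilon\langle\zeta\rangle^2$. Using $|\beta|^2\le1+|\beta|^{2s}$,
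$$\begin{aligned}\frac d{dt}\int v^2\phi_t&=\int(\nabla v^\top\mathsf a\nabla v-2v\nabla v\cdot\beta)\phi_t\\&\ge\frac1{2L}\int|\nabla v|^2\phi_t-2L\int v^2\phi_t-C\varepsilon^{2s}\|f\|_\infty^2.\end{aligned}$$
Multiplying by $e^{2Lt}$ and integrating gives
$$\int_0^1\!\!\int|\nabla v|^2\phi_t\,dy\,dt\le C\big(\|f\|^2_{L^2(\phi)}+\varepsilon^{2s}\|f\|_\infty^2\big).\tag{A.3}$$

*Remainder.* Let $\nu_t=\sum_{j=0}^k\varepsilon^j\nu^j$. By (A.2),
$$\frac d{dt}\int v\nu_t=-\int\nabla v\cdot\Big(\mathcal J\nu_t-\sum_{l\ge1,\ j+l\le k}\varepsilon^{j+l}\mathcal J_l\nu^j\Big).$$
By the Taylor bounds and $k+1\ge s$, the bracket is $O(\varepsilon^s\langle\zeta\rangle^C)\phi_t$, uniformly in $t\le1$. As $t\downarrow0$, $\int v\nu_t\to v(0,0)=\mathbb Ef(Y_1)$. Integrate over $t$, and apply the Cauchy–Schwarz inequality with (A.3). ∎

## Appendix B: Proof of Technical Results for Theorems 3.1 and 3.2

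### B.1 Proof of Lemma 5.1

For a polynomial vector field $w$ of degree at most four, let $\phi[w]$ be the image of $\phi$ under $y\mapsto y+w(y)$. Suppose $\delta=|w|$ is small, and put $R=\delta^{-1/6}$.

By the contraction principle, each $|y|\le R$ has exactly one preimage $y'$ with $|y'|\le2R$, and $y'=y-w(y)+O(\delta^2\langle y\rangle^7)$. Since $\delta\langle y\rangle^5$ is small on this ball, these preimages contribute the density
$$\frac{\phi(y')}{\det(I+\partial w(y'))}=\phi-\mathrm{Div}(w\phi)+O(\delta^2\langle y\rangle^{10})\phi.$$
The rest of $\phi[w]$ comes from $|y'|>R/2$ and has mass $O(\delta^4)$. The same bound holds for the integral of $|\phi-\mathrm{Div}(w\phi)|$ over $|y|>R$. Thus $\phi[w]\sim_{C\delta^2}\phi-\mathrm{Div}(w\phi)$, and Lemma A.2 gives
$$H(\phi[w],\phi[w'])\le C\big(|w-w'|+|w|^2+|w'|^2\big).\tag{B.1}$$
This bound is trivial when $|w|$ or $|w'|$ is not small.

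Put $w^\iota_x=\varepsilon\mu b(x)+\iota\varepsilon q(a(x),\partial a(x);\cdot)$. Proposition 2.1 with smoothness $\bar s$, together with Lemma A.2, gives in the same way
$$H(P^\iota_\theta(x),\phi[w^\iota_x])\le C\varepsilon^{\bar s},\qquad H(P^\iota_\theta(x),\phi)\le C\varepsilon.\tag{B.2}$$
The second bound settles the case $i<i_0$, where $\xi'_i=\xi_i$.

Now let $i\ge i_0$, $x=\xi_i$ and $z=\xi'_i$. We may assume $\delta_i:=\varepsilon+|U_i|+m^{-1/2}|V_i|\le1$, since otherwise the claim is trivial. By (B.2), the law of $Y_i+w_i(Y_i)$ is within $C\varepsilon^{\bar s}$ of $\phi[w']$, where, coefficientwise,
$$w'=w^\iota_x+w_i\circ(\mathrm{id}+w^\iota_x)=w^\iota_x+w_i+O(\delta_i^2).$$
Write $a=a(x)$ and $T=I_r\otimes a^{1/2}(a^{-1/2}a(z)a^{-1/2})^{1/2}a^{-1/2}$. This matrix maps $\phi$ to $\mathcal N(0,\Sigma\otimes a(z))$. So $P^{1-\iota}_\theta(z)$ is within $C\varepsilon^{\bar s}$ of $\phi[w'']$, where by H2
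$$w''=T-I+w_z^{1-\iota}\circ T=\tfrac12I_r\otimes\partial a(x)[U_i]a^{-1}+w_x^{1-\iota}+O(\varepsilon^{\bar s}+|U_i|^{\bar s}).$$

Compare these expressions using (2.3). The $q$-terms differ by $O(\varepsilon e_i/\sqrt\tau)=O(m^{-1/2}e_i)$, because $q$ depends on $g$ only through $gB$. The linear terms differ by $O(e_i|V_i|)$, because $U_i=D_{\sqrt\tau}V_i$. The feedback is $O(m^{-1/2}|V_i|)$. Finally, $|w'|+|w''|\le C\delta_i$ and $\delta_i^2\le C(\varepsilon^{\bar s}+|U_i|^{\bar s}+m^{-1/2}|V_i|)$. The lemma follows from (B.1). ∎

### B.2 Proof of Lemma 5.2

Let $w_i^\circ$ be the sum of the first two terms of (2.3), evaluated at $Y_i$. By (2.2), $V_{i_0}=0$ and
$$V_{i+1}=\Phi V_i+D_{m^{-1/2}}w_i^\circ,\qquad\Phi=e^{A/m}-BG/m=I+(A-BG)/m+O(m^{-2}).$$
A quadratic Lyapunov function for $A-BG$ shows that $|\Phi^j|\le Ce^{-cj/m}$ for $m\ge m_0$.

Put $v=\max_{i\le n}\|V_i\|_{L^4}$, which is finite by induction. Since $|U_i|\le\sqrt\tau|V_i|$, we have $\|w_i^\circ\|_{L^4}\le C(\varepsilon+\sqrt\tau v)$. The field $q(\hat a_i,\hat g_i;\cdot)$ is centred under $\mathcal N(0,\Sigma\otimes\hat a_i)$. The moment estimates of Section 2.2.2 therefore give
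$$|\mathbb E[w_i^\circ\mid\xi_0,\dots,\xi_i]|\le C\varepsilon(e_i+\varepsilon+|U_i|).$$
Solve the linear recursion. Apply Burkholder's inequality to the centred terms and Minkowski's inequality to the conditional means. As $|D_{m^{-1/2}}|\le Cm^{-1/2}$ and $\varepsilon\sqrt m=\sqrt\tau$, we obtain
$$v\le C(\varepsilon+\sqrt\tau v)+C\sqrt\tau(\eta+\varepsilon+\sqrt\tau v).$$
For small $\tau_0$ this gives $v\le C(\varepsilon+\eta\sqrt\tau)$. Condition (5.1) yields the stated bounds. ∎

### B.3 Proof of Lemma 5.3

We use local polynomial regression on the last $m$ steps. By the Markov property, assume $i=m$ and $\xi_0=x$.

Let $\psi(t,y)$ be the vector of monomials of weight at most $k$. Put
$$y_j=D_{\sqrt\tau}^{-1}(\xi_j-e^{j\Delta A}x),\qquad\psi_j=\psi(j/m,y_j),\qquad\Gamma=m^{-1}\sum_{j<m}\psi_j\psi_j^\top.$$
The $y_j$ have bounded moments of all orders.

Fix an entry of $a$, and let $O_j$ be the same entry of $Y_j^r(Y_j^r)^\top$. Let $\vartheta^\top\psi$ be the corresponding polynomial in (A.1) with $u=\sqrt\tau$. The conditional mean of $O_j$ is $\vartheta^\top\psi_j+O(\varepsilon+\tau^{s/2}\langle y_j\rangle^s)$, and $\varepsilon+\tau^{s/2}\le Cm^{-1/2}$. By Burkholder's inequality,
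$$\Big\|m^{-1}\sum_{j<m}\psi_j(O_j-\vartheta^\top\psi_j)\Big\|_{L^l}\le C_lm^{-1/2}\quad\text{for every }l.\tag{B.3}$$

Let $\hat\vartheta$ be the least squares estimator, set to zero if $\Gamma$ is singular. Estimate the entry of $a(\xi_m)$ by $\hat\vartheta^\top\psi(1,y_m)$, and that of $\partial a(\xi_m)D_{\sqrt\tau}$ by $\hat\vartheta^\top\partial\psi(1,y_m)$. Project $\hat a_m$ on the convex set in H1, and clip the entries of $\hat g_m$ to $[-L,L]$. In the Frobenius norm, neither operation increases $e_m$. By (A.1),
$$e_m\le C\min\{1,(|\hat\vartheta-\vartheta|+m^{-1/2})\langle y_m\rangle^s\}.$$
In view of (B.3), it remains to prove that $\mathbb P(\lambda_{\min}(\Gamma)<\Delta^\alpha)=O(\Delta^4)$.

Drive $Y^\circ$ by the same Brownian motion as the chain, rescaled from $[0,\tau]$ to $[0,1]$. For either chain, $\|y_j-Y^\circ_t\|_{L^l}\le C_l(\sqrt\tau+m^{-1/2})$ when $|t-j/m|\le1/m$. So $\Gamma$ differs by $O(\Delta^{1/(2s+2)})$, in every $L^l$, from
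$$\Gamma^\circ=\int_0^1\psi(t,Y_t^\circ)\psi(t,Y^\circ_t)^\top dt.$$
It now suffices to show that $\mathbb P(\lambda_{\min}(\Gamma^\circ)\le u)\le C_lu^l$ for all $l$.

Fix a unit vector $h$, put $\pi=h^\top\psi$, and split $[0,1]$ into $M$ equal intervals. Condition on the past at the left end $t_0$ of one interval, with $Y^\circ_{t_0}=y_0$. The polynomial $\pi(t_0+t,e^{tA}y_0+y)$ has weight at most $k$. Inverting the substitution shows that its norm is at least $c\langle y_0\rangle^{-k}$. Since $Y^\circ_t$ has a positive density for $t>0$, equivalence of norms shows that the integral $F$ of $\pi(t,Y_t^\circ)^2$ over the interval has conditional mean at least $c_M\langle y_0\rangle^{-2k}$.

The inequality of Carbery and Wright (2001) states that $\mathbb P(|F|\le u\,\mathbb E|F|)\le C_ku^{1/(2k)}$ for Gaussian polynomials of degree at most $2k$. It passes to their $L^2$ limits. If $\langle y_0\rangle\le u^{-1/(4k)}$, the conditional probability of $\{F\le u\}$ is thus at most $C_Mu^{1/(4k)}$. Iterating over the intervals and using Gaussian tails gives
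$$\mathbb P(h^\top\Gamma^\circ h\le u)\le C_Mu^{M/(4k)}.$$
If $|\Gamma^\circ|\le1/u$ and $\lambda_{\min}(\Gamma^\circ)\le u$, then $h^\top\Gamma^\circ h\le3u$ at one of the $O(u^{-C})$ points of a $u^2$-net of the sphere. As $M$ is arbitrary and $\Gamma^\circ$ has all moments, the claim follows. ∎

## Appendix C: Proof of Technical Results for Theorem 3.3

### C.1 A Coupling of the Two Chains

Fix a parameter, and let $K^\iota_j(x)$ be the law of chain $\iota$ after $j$ steps from $x$, taken modulo $\mathbb Z^d$. Put $M=\lceil\Delta^{-1}\rceil$, $M'=\lceil\Delta^{-1/2}\rceil$ and $t'=M'\Delta$.

By (B.2) and Lemma A.1, $\mathrm{TV}(K^1_{M'}(z),K^0_{M'}(z))\le C\sqrt{t'}$. By (B.2) with step $t'$, $K^1_{M'}(x)$ is within $C\sqrt{t'}$ of $\mathcal N(x,t'a(x))$ modulo $\mathbb Z^d$. Therefore
$$\mathrm{TV}(K^1_{M'}(x),K^0_{M'}(z))\le C\big(\Delta^{1/4}+\Delta^{-1/4}|x-z|\big).\tag{C.1}$$

We couple the chains in cycles of $M$ steps.

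- If they agree modulo $\mathbb Z^d$ at the start of a cycle, they use the same Brownian motion for $M-M'$ steps. Over the last $M'$ steps, their end points are coupled maximally.
- Otherwise, their end points are coupled maximally over the whole cycle.

In a maximal stretch, each path is filled in from its own conditional law.

During the synchronous steps, the strong error bound for the Euler scheme shows that the positions differ by $O(\varepsilon)$ in every $L^l$, modulo $\mathbb Z^d$. So do the standardised increments. By (C.1), agreement is lost over a cycle with probability $O(\Delta^{1/4})$.

Aronson's (1968) Gaussian lower bound, whose constants depend only on ellipticity and on bounds for $b$ and $\partial a$, gives $K^1_M(x)\ge c\,\mathrm{Leb}$. Hence, for all $x,z,\iota,\iota'$,
$$\mathrm{TV}(K^1_M(x),K^0_M(x))\le C\Delta^{1/4},\qquad\mathrm{TV}(K^\iota_M(x),K^{\iota'}_M(z))\le1-c/2.\tag{C.2}$$
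After $j$ cycles the chains disagree with probability at most $(1-c/2)^j+C\Delta^{1/4}$. For $m\ge\Delta^{-5/4}$, the expected number of non-synchronous steps among the first $m$ is therefore at most
$$C(M+m\Delta^{1/4})\le Cm\Delta^{1/4}.\tag{C.3}$$

### C.2 Proof of Lemma 5.4

Put $\eta=m^{-1/2}\le\varepsilon$ and
$$S(x,y)=\tfrac12\mathrm{Tr}\big[a_0^{-1}(a-a_0)(a_0^{-1}yy^\top-I)\big]+\varepsilon(b-b_0)^\top a_0^{-1}y,$$
with the coefficients evaluated at $x$. This function and its first derivatives are $O(\eta\langle y\rangle^2)$.

Let $\nu^0_\theta$ be the density of $P^0_\theta(x)$. Let $\nu^1_\theta$ be the expansion of Proposition 2.1 with smoothness $J+1$. It is within $C\Delta^{2p}$ of $P^1_\theta(x)$ in total variation.

On $|y|\le\log(1/\Delta)$ we have $|\sum\varepsilon^jc_j|\le\frac12$. The coefficients of the $c_j$ are Lipschitz functions of the derivatives of $a$ and $b$. Passing from $\theta_0$ to $\theta$ thus changes $\sum\varepsilon^jc_j$ by $\varepsilon(b-b_0)^\top a_0^{-1}y+O(\varepsilon\eta\langle y\rangle^C)$. Expanding the Gaussian factors as well, we find on this ball, for both $\iota$,
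$$\nu^\iota_\theta/\nu^\iota_{\theta_0}=1+S+O(\varepsilon\eta\langle y\rangle^C).$$
The complement of the ball has probability smaller than any power of $\Delta$ under all four transition laws.

Take $\nu^\iota_\theta/\nu^\iota_{\theta_0}-1$ on the ball and zero outside it. Its mean under $P^\iota_{\theta_0}(x)$ is $O(\Delta^{2p})$, which is $O(\varepsilon\eta)$. Subtract this mean and call the result $\chi^\iota(x,y)$. Then $\chi^\iota$ is centred, $|\chi^\iota|\le\frac12$, and
$$\|\chi^\iota-S\|_{L^2(P^\iota_{\theta_0}(x))}\le C\varepsilon\eta,\qquad\mathrm{TV}\big((1+\chi^\iota)P^\iota_{\theta_0}(x),P^\iota_\theta(x)\big)\le C\Delta^{2p}.\tag{C.4}$$

Let $\Pi$ be the coupling of Section C.1 under $\theta_0$, started from the given states and restricted to $m'$ steps. Our kernel is the conditional law under $\Pi$ of one path given the other. It does not depend on $\theta$.

Let $\chi_j^\iota$ be the value of $\chi^\iota$ at step $j$ of chain $\iota$, and put $\ell^\iota=\prod_j(1+\chi_j^\iota)$. By (C.4), the error of the kernel is at most
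$$Cm\Delta^{2p}+\mathbb E_\Pi|\ell^1-\ell^0|.$$

Group the terms of $\sum_j(\chi_j^1-\chi_j^0)$ into single synchronous steps and whole maximal stretches. Each group is centred given the joint past. By (C.4) and the bounds on $S$, a synchronous step contributes $O(\Delta\eta^2)$ to the variance. A stretch contributes $O(\eta^2)$ times its length, since each of its two sums is a martingale in its own filtration. With (C.3), this gives
$$\mathbb E\Big(\sum_j(\chi_j^1-\chi_j^0)\Big)^2+\mathbb E\sum_j(\chi_j^1-\chi_j^0)^2\le C\Delta^{1/4},\qquad\mathbb E\sum_j(\chi_j^\iota)^2\le C.$$

The function $F(u)=\log(1+u)-u$ satisfies $|F(u)-F(u')|\le2(|u|+|u'|)|u-u'|$ on $[-\frac12,\frac12]$. The Cauchy–Schwarz inequality now yields $\mathbb E|\log(\ell^1/\ell^0)|\le C\Delta^{1/8}$. Also, $\mathbb E\ell^\iota=1$ and $\mathbb E(\ell^\iota)^2\le(1+C\eta^2)^m\le C$. Hence
$$\mathbb E|\ell^1-\ell^0|=2\,\mathbb E(\ell^1-\ell^0)_+\le2\,\mathbb E\big[\ell^1\min\{1,|\log(\ell^1/\ell^0)|\}\big]\le C\Delta^{1/16}.\qquad∎$$

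### C.3 Proof of Lemma 5.5

Let $F(z)=z$ or $F(z)=zz^\top$, and correspondingly $f=b$ or $f=a$.

For the diffusion we combine several lags, as in Stanton (1997). Choose $\gamma_1,\dots,\gamma_p$ with $\sum_l\gamma_ll^h=\mathbf 1_{\{h=1\}}$ for $1\le h\le p$, and set
$$O_j=\Delta^{-1}\sum_{l=1}^p\gamma_lF(\xi_{j+l}-\xi_j).$$
The Itô–Taylor formula of order $p$ gives $\mathbb E[O_j\mid\xi_0,\dots,\xi_j]=f(\xi_j)+O(\Delta^p)$.

For the Euler scheme take $O_j=F(\xi_{j+1}-\xi_j)/\Delta$. The same identity then holds with $f=b$ or $f=a+\Delta bb^\top$. In all cases $\mathbb E|O_j|^2\le C\sigma^2$, where $\sigma=1/\varepsilon$ for the first choice of $F$ and $\sigma=1$ for the second.

Let $K=\lceil\Delta^{-1/(100(J+d))}\rceil$, and let $\psi$ list the real orthonormal trigonometric functions with frequencies at most $K$. Then $|\psi|^2\le CK^d$. Jackson's theorem gives $f_K$ in their span with
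$$\|f-f_K\|_{J,\infty}\le CK^{-(s-1-J)}\le C\Delta^p.$$

Regress $O_j$ on $\psi(\xi_j)$ for $j\le i-p$. Call the fitted function $\hat f$ and the normalised Gram matrix $\Gamma$. For $j\ge M$, the law of $\xi_j$ modulo $\mathbb Z^d$ is within $C\Delta^{1/4}$ of a measure bounded below by $c\,\mathrm{Leb}$. Since $K^d\Delta^{1/4}\to0$, we have $\mathbb E\Gamma\ge c'I$. The second bound in (C.2) gives
$$\mathbb E|\Gamma-\mathbb E\Gamma|^2\le CK^{2d}M/i\le C\Delta^{1/4}.$$
Thus $\Gamma\ge c'I/2$ outside an event of probability $O(\Delta^{1/4})$.

The centred terms $\psi(\xi_j)(O_j-\mathbb E[O_j\mid\xi_0,\dots,\xi_j])$ are orthogonal at lags of at least $p$. Hence the average of $\psi(\xi_j)(O_j-f_K(\xi_j))$ has $L^2$ norm at most $CK^{d/2}\sigma i^{-1/2}$. As $\|h^\top\psi\|_{J,\infty}\le CK^{J+d/2}|h|$,
$$\mathbb E\big[\|\hat f-f\|_{J,\infty}^2;\ \Gamma\ge c'I/2\big]\le CK^{2(J+d)}\sigma^2/i\le C\Delta^{-1/50}\sigma^2/i.$$
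By Chebyshev's inequality, for any fixed $c''>0$ we have $\|\hat f-f\|_{J,\infty}\le c''\sigma\Delta^{-1/50}i^{-1/2}$ with probability $1-O(\Delta^{1/50})$.

For the Euler scheme, subtract $\Delta\hat b\hat b^\top$ from the second fit. On the event above this adds an error $O(\Delta\|\hat b-b\|_{J,\infty})$, which is of smaller order. Finally, the model is totally bounded for $\rho$. Let $\hat\theta_i$ be a point nearest to $(\hat b,\hat a)$ in a finite $i^{-1/2}$-net of the model. For small $c''$ it has the stated accuracy. ∎

## References

Aït-Sahalia, Y. (2008). Closed-form likelihood expansions for multivariate diffusions. *Ann. Statist.* 36.

Aronson, D. G. (1968). Non-negative solutions of linear parabolic equations. *Ann. Scuola Norm. Sup. Pisa* 22.

Bogachev, V. I., Röckner, M. and Shaposhnikov, S. V. (2016). Distances between transition probabilities of diffusions and applications to nonlinear Fokker–Planck–Kolmogorov equations. *J. Funct. Anal.* 271.

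Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.* 8.

Carter, A. V. (2007). Asymptotic approximation of nonparametric regression experiments with unknown variances. *Ann. Statist.* 35.

Dalalyan, A. and Reiß, M. (2006). Asymptotic statistical equivalence for scalar ergodic diffusions. *Probab. Theory Related Fields* 134.

Dalalyan, A. and Reiß, M. (2007). Asymptotic statistical equivalence for ergodic diffusions: the multidimensional case. *Probab. Theory Related Fields* 137.

Davie, A. M. (2015). Pathwise approximation of stochastic differential equations using coupling. Preprint.

Fukasawa, M. and Ogihara, T. (2020). Malliavin calculus techniques for local asymptotic mixed normality and their application to degenerate diffusions. arXiv:2005.14599.

Genon-Catalot, V. and Larédo, C. (2014). Asymptotic equivalence of nonparametric diffusion and Euler scheme experiments. *Ann. Statist.* 42.

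Gloter, A. and Yoshida, N. (2021). Adaptive estimation for degenerate diffusion processes. *Electron. J. Stat.* 15.

Gobet, E. (2001). Local asymptotic mixed normality property for elliptic diffusion: a Malliavin calculus approach. *Bernoulli* 7.

Grama, I. and Nussbaum, M. (1998). Asymptotic equivalence for nonparametric generalized linear models. *Probab. Theory Related Fields* 111.

Hairer, M., Mattingly, J. C. and Scheutzow, M. (2011). Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. *Probab. Theory Related Fields* 149.

Iguchi, Y. and Beskos, A. (2023). Parameter inference for hypo-elliptic diffusions under a weak design condition. arXiv:2312.04444.

Iguchi, Y., Beskos, A. and Graham, M. (2022). Parameter estimation with increased precision for elliptic and hypo-elliptic diffusions. arXiv preprint.

Iguchi, Y., Beskos, A. and Graham, M. (2023). Parameter inference for degenerate diffusion processes. arXiv:2307.16485.

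Jacod, J. and Shiryaev, A. N. (2003). *Limit Theorems for Stochastic Processes*, 2nd ed. Springer.

Kessler, M. (1997). Estimation of an ergodic diffusion from discrete observations. *Scand. J. Statist.* 24.

Le Cam, L. (1986). *Asymptotic Methods in Statistical Decision Theory*. Springer.

Mariucci, E. (2016). Asymptotic equivalence of discretely observed diffusion processes and their Euler scheme: small variance case. *Stat. Inference Stoch. Process.* 19.

Milstein, G. and Nussbaum, M. (1998). Diffusion approximation for nonparametric autoregression. *Probab. Theory Related Fields* 112.

Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. *Ann. Statist.* 24.

Reiß, M. (2011). Asymptotic equivalence for inference on the volatility from noisy observations. *Ann. Statist.* 39.

Stanton, R. (1997). A nonparametric model of term structure dynamics and the market price of interest rate risk. *J. Finance* 52.

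Wang, Y. (2002). Asymptotic nonequivalence of GARCH models and diffusions. *Ann. Statist.* 30.
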